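\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\sat}{\mathrm{sat}}
\newcommand{\alarm}{\mathrm{alarm}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\gain}{\mathrm{Gain}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Mach}{\mathcal{M}}
\newcommand{\Net}{\mathcal{N}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\keyIdeas}{\subparagraph*{Key ideas.}}

\title{Stability of First-In-First-Out Queueing Networks\\ Is Undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

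\begin{abstract}
A multiclass queueing network has finitely many stations and finitely many classes of jobs.
The class of a job determines where it is served, for how long, and where it goes next.
In a first-in-first-out (FIFO) network each station serves its jobs in the order of arrival.
A network is stable if the Markov chain it defines is positive recurrent.
It has been known since 1994 that a FIFO network can be unstable although no station is overloaded,
and in 2002 Gamarnik conjectured that stability under FIFO is undecidable.
We prove the conjecture for networks with Poisson arrivals, exponential service times,
Markovian routing and infinite buffers.
We show that
(a)~no algorithm distinguishes stable FIFO networks from transient ones;
(b)~finiteness of the long-run average number of jobs, and stability of the FIFO fluid model,
are undecidable as well; and
(c)~all this holds for one fixed network whose mean service times vary along a line segment.
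In particular, the stability region of that network is not semialgebraic.
\end{abstract}

\section{Introduction}

\subparagraph*{Multiclass queueing networks and the FIFO discipline.}
In a \emph{multiclass queueing network}, jobs enter from outside, visit a sequence of stations, and leave.
Several classes of jobs, with different service times and routes, may share a station.
A \emph{discipline} tells the station which job to serve next.
The \emph{first-in-first-out (FIFO)} discipline picks the job that reached the station first.
Queue lengths are counters that go up and down at random.
However, a FIFO network is more than a counter system, since its configuration also records
the order of the jobs in every queue.

\subparagraph*{FIFO networks in performance analysis.}
Multiclass networks model production lines, packet networks and computer systems,
and FIFO is the default discipline in many of them.
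The first question about such a model is whether it is \emph{stable}, that is, whether it has a steady state.
We refer to~\cite{Bramson08} for the theory.

\subparagraph*{Previous results for FIFO networks.}
For stability, the \emph{load} of each station, which is the work it receives per time unit, has to be below $1$.
The following is known about the converse.
(a)~The load condition suffices if the classes at each station have the same mean service
time~\cite{Kelly79,Bramson96}, or if the network is feedforward~\cite{Dai95}.
Further sufficient conditions appear in~\cite{ChenZhang97}.
(b)~The load condition does not suffice in general~\cite{Bramson94,Seidman94}.
(c)~A network is stable if its deterministic \emph{fluid model} is stable~\cite{Dai95}.
For FIFO, the fluid model is a system of equations with state-dependent delays,
and no characterization of its stability has been found.

\subparagraph*{The stability problem.}
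Gamarnik~\cite{Gamarnik02} proved that stability is undecidable for constrained random walks and
for a class of generalized priority policies, and he conjectured the same for common policies, among them FIFO.
Gamarnik and Katz~\cite{GK09} proved undecidability for static priority policies.
Their networks are deterministic, start in a given configuration, and use finite buffers and zero service times.
Both reductions use the policy to program a counter machine.
In our setting there is no policy to program, every single event is random,
and stability depends on the behavior from all large configurations, with the jobs in any order.

\subparagraph*{Motivating example.}
Suppose that the layout and the routes of a FIFO system are fixed, and a designer tunes the service times
with a single parameter.
One would like to compute the finitely many thresholds at which the system switches between stable and unstable.
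We show that there can be infinitely many switches, and that no algorithm tells on which side a given value lies.

\subparagraph*{Our contributions.}
We construct FIFO networks $\Net_\iota$, for $\iota\in[0,1]$, with all loads below $1$.
They have the same stations, classes, arrival rates and routing, and their mean service times are
positive affine functions of $\iota$.
Our results are as follows:
\begin{enumerate}
\item Stability of the fluid model of $\Net_\iota$ is undecidable (Theorem~\ref{th:fluid}).
\item Stability of $\Net_\iota$ is undecidable, even under the promise that the network is
either stable with a finite long-run average number of jobs, or transient (Theorem~\ref{th:main}).
This proves the conjecture of~\cite{Gamarnik02} for FIFO.
\item The set of $\iota$ for which $\Net_\iota$ is stable has infinitely many connected components
(Corollary~\ref{cor:region}).
\end{enumerate}

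Our construction resembles the method of Chatterjee, Henzinger and Otop~\cite{CHO20}
for long-run averages of counters in vector addition systems.
They split the counters into two groups according to their \emph{gain}.
They then describe an infinite behavior by a finite witness:
one group keeps returning to a \emph{recurring configuration},
while the other is driven by phases so long that the past no longer matters.
Our hard instances have a similar structure.
Our network spends most of its time in a long phase in which one group of stations has negative gain.
These stations become empty, which erases the order of their jobs.
The other stations have constant gain, so each is described by one number.
Between recurring configurations these numbers are transformed by a piecewise-linear map that we can prescribe.
We take the terms \emph{gain} and \emph{recurring configuration} from~\cite{CHO20}.

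\subparagraph*{Related works.}
Replacing random increments by their expected gain is the fluid method of Rybko and Stolyar~\cite{RS92}
and Dai~\cite{Dai95}.
Our amplifier delays a stream of short jobs many times over.
This effect drives the unstable networks of Bramson~\cite{Bramson94}, and a related one is used in
adversarial queueing~\cite{BGL05}.
Section~\ref{s:sat} adapts known techniques: the recursion with which Hooper~\cite{Hooper66} controls
arbitrary initial configurations, the encoding of stacks by Siegelmann and Sontag~\cite{SS95},
and their combination by Blondel, Bournez, Koiran and Tsitsiklis~\cite{BBKT01} for saturated linear systems.
We give full proofs there, as we need a version that tolerates perturbations.
Stability of the deterministic Skorokhod problem from a given initial state is undecidable~\cite{GK15}.
Finally, Baeumer and Kresin~\cite{BK26} recently showed that stationarity of signed ReLU Hawkes processes is undecidable.
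They too have to handle all initial states and Poisson fluctuations.
However, their model has interactions of both signs built in, whereas jobs in a FIFO network can only delay each other.

\section{Preliminaries}

We write $x[i]$ for the $i$-th component of a vector $x$, and $|x|$ for its $\ell_1$-norm.
We put $y^+=\max(y,0)$ and $\sat(y)=\min(y^+,1)$, applied to vectors componentwise.
Neighborhoods and interiors in a cube $[0,1]^d$ are relative to the cube.
Statements about derivatives of Lipschitz functions hold almost everywhere.

\subsection{FIFO networks}

A \emph{FIFO network} consists of finite sets of \emph{stations} and \emph{classes},
where each class $c$ belongs to one station $v$, written $c\in v$, together with
(1)~arrival rates $\lambda_c\ge0$,
(2)~mean service times $m_c>0$, and
(3)~a substochastic routing matrix $P$ of spectral radius below $1$.
Jobs of class $c$ enter as a Poisson process of rate $\lambda_c$.
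Each station has one server and one unbounded queue, which is served in the order of arrival.
A job of class $c$ needs an exponential service time with mean $m_c$.
It then becomes a job of class $c'$ with probability $P_{cc'}$, and leaves with the remaining probability.
All these choices are independent.
The \emph{load} of $v$ is $\sum_{c\in v}m_c\bar\lambda_c$, where $\bar\lambda=\lambda+P^{\top}\bar\lambda$.

\subparagraph*{Configurations and paths.}
A \emph{configuration} lists, for each station, the classes of its jobs in order.
The network is a continuous-time Markov chain on the countable set of configurations,
and the empty configuration is reachable from every other one.
On a path of this chain, $Q_c(t)$ is the number of jobs of class $c$ at time $t$,
and $A_c(t)$, $D_c(t)$ count the arrivals to and departures from $c$ up to time $t$.
The \emph{workload} of $v$ is $W_v=\sum_{c\in v}m_cQ_c$.

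\subsection{Fluid semantics}

\subparagraph*{Fluid solutions.}
A \emph{fluid solution} consists of continuous functions $Q_c,A_c,D_c\colon[0,\infty)\to[0,\infty)$,
where $A_c$ and $D_c$ are nondecreasing and start at $0$, such that, with $W_v$ as above,
\begin{gather}
A_c(t)=\lambda_ct+\textstyle\sum_{c'}P_{c'c}D_{c'}(t),\qquad Q_c(t)=Q_c(0)+A_c(t)-D_c(t),\label{e:flow}\\
t-\textstyle\sum_{c\in v}m_cD_c(t)\ \text{ is nondecreasing, and is constant while }W_v>0,\label{e:idle}\\
D_c(t+W_v(t))=Q_c(0)+A_c(t)\quad\text{for }c\in v.\label{e:fifo}
\end{gather}
These are the standard FIFO fluid equations~\cite{Bramson96,Bramson08}.
Fluid solutions are Lipschitz, with a constant that depends only on the network.
They are closed under time shifts and under the scaling $Q(t)\mapsto Q(zt)/z$.
They are not determined by $Q(0)$.

\subparagraph*{Regular paths.}
On a path of the Markov chain, let $B_c(t)$ be the time spent serving class $c$ up to $t$.
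The path is \emph{$(\eta,z)$-regular} if for all $c$ and all $t\ge0$ both
\[
\big|A_c(t)-\lambda_ct-\textstyle\sum_{c'}P_{c'c}D_{c'}(t)\big|
\quad\text{and}\quad
\big|m_cD_c(t)-B_c(t)\big|
\]
are at most $\eta(z+t)$.
Apply the strong law of large numbers to the arrival, service and routing sequences, and note that $B_c(t)\le t$.
It follows that for each $\eta>0$ the probability of being $(\eta,z)$-regular tends to $1$ as $z\to\infty$,
uniformly in the initial configuration.
We use the usual fluid limit in the following form.

\begin{lemma}\label{l:limit}
Consider a sequence of $(\eta_i,z_i)$-regular paths with $\eta_i\to0$ and $z_i\to\infty$,
and times $t_i=O(z_i)$ at which the $i$-th path has $O(z_i)$ jobs.
Shift the $i$-th path by $t_i$ and scale it by $z_i$.
Then a subsequence converges, uniformly on bounded intervals, to a fluid solution.
\end{lemma}
\begin{proof}
The functions $B_c$ are $1$-Lipschitz, so after shifting and scaling they converge along a subsequence,
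and we may assume that the initial queue lengths converge too.
By regularity, $D_c$, $A_c$ and $Q_c$ converge as well, and the limit satisfies~\eqref{e:flow} and $m_cD_c=B_c$.
A server idles only when its station is empty, which gives~\eqref{e:idle}.
On the $i$-th path, let $t'\ge t$ be the first time at which all jobs present in $v$ at time $t$ have been served.
Then $D_c(t')=Q_c(0)+A_c(t)$ for $c\in v$.
Moreover, $t'-t=\sum_{c\in v}(B_c(t')-B_c(t))=W_v(t)+O(\eta_i(z_i+t'))$.
This gives~\eqref{e:fifo} in the limit.
\end{proof}

\section{Problems}

In this section we define the decision problems. In all of them the data of the network are rational.

\begin{definition}[The stability and long-run average problems]
A FIFO network is \emph{stable} (resp., \emph{transient}) if its empty configuration is
positive recurrent (resp., transient).
The \textbf{stability} problem asks whether a given network is stable.
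The \textbf{long-run average} problem asks whether
$\liminf_{t\to\infty}\frac1t\int_0^t|Q(s)|\,ds$ is almost surely finite.
\end{definition}

A transient network almost surely visits each configuration only finitely often,
since each configuration leads to the empty one.
Hence $|Q(t)|\to\infty$, and the long-run average is infinite.

\begin{definition}[The fluid stability problem]
The fluid model of a network is \emph{stable} if there is $H$ such that every fluid solution has
$Q(t)=0$ for all $t\ge H|Q(0)|$.
The \textbf{fluid stability} problem asks whether this holds for a given network.
\end{definition}

We rely on one result from queueing theory, stated here for our model.

\begin{theorem}[Dai~\cite{Dai95}, Dai and Meyn~\cite{DaiMeyn95}; see also {\cite[Chapter~4]{Bramson08}}]\label{th:dai}
If the fluid model of a FIFO network is stable, then the network is stable
and its long-run average number of jobs is almost surely finite.
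\end{theorem}

\subparagraph*{The source of undecidability.}
We fix a deterministic counter machine $\U$, with zero tests, that receives an input $k\in\mathbb N$
in its first counter and accepts, rejects, or runs forever.
We choose $\U$ so that no decidable set contains all accepted inputs and no rejected one.
Such a machine exists because counter machines compute all partial recursive functions~\cite{Minsky67}:
let $\U$ accept if the $k$-th program outputs $0$ on input $k$, and reject if it outputs $1$.

\section{Results on saturated linear systems}\label{s:sat}

We turn $\U$ and $k$ into a map on a cube.
If $\U$ accepts $k$, all orbits will die out.
If $\U$ rejects $k$, there will be a periodic orbit that absorbs all nearby ones.

\subsection{A machine that can be started anywhere}

The machine $\Mach_k$ has a finite control, which includes a state $q$ of $\U$ and a bit $i$,
and several stacks that hold infinite words.
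There are two \emph{fuel} stacks $X_0,X_1$ and one stack for each counter of $\U$, all over $\{1,\#\}$.
The \emph{height} of such a stack is the number of $1$s above its topmost $\#$, possibly infinite.
There is also a call stack.

The input enters only through the number $\iota=4^{-k}$ and a register $u\in[0,1]$.
The instruction ``repeat $k$ times'' first sets $u:=\iota$.
While $u\le\frac13$, it executes its body and sets $u:=\min(1,4\max(u,\iota))$.
It ends if $u\ge\frac23$, and the machine stops if $\frac13<u<\frac23$.
This loop runs exactly $k$ times when entered from the top, and finitely often from any value of $u$.

The machine executes the following procedure $\textsc{Run}(i)$.
A call saves $q$ and the calling line on the call stack, and a return restores them.
Both flip the bit $i$.
\begin{enumerate}
\item Push $\#$ on $X_{1-i}$ and on the counter stacks, and set $q$ to the initial state.
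      Repeat $k$ times: increment the first counter.
\item While the top of $X_i$ is $1$: pop $X_i$; call $\textsc{Run}(1-i)$;
      perform one step of $\U$; push $1$ on $X_{1-i}$.
\item While the top of $X_{1-i}$ is $1$: pop $X_{1-i}$; call $\textsc{Run}(1-i)$;
      decrement all positive counters; push $1$ on $X_i$.
\item Repeat $k$ times: decrement the first counter if it is positive.
      Then pop $X_{1-i}$ and the counter stacks, and return.
\end{enumerate}
If $q$ is accepting after a step of $\U$, the machine stops.
If $q$ is rejecting, the machine \emph{restarts}: it jumps to the \emph{start configuration},
where the control is at the beginning of $\textsc{Run}(0)$, $u=0$, $X_0=1^\omega$,
and every other stack repeats one fixed letter.

\begin{lemma}\label{l:machine}
If $\U$ accepts $k$, then $\Mach_k$ has no infinite run from any configuration.
If $\U$ rejects $k$, then the run from the start configuration reaches a restart.
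\end{lemma}
\begin{proof}
Suppose that $\U$ halts on $k$ after $h\ge1$ steps.
The \emph{fuel} of a call $\textsc{Run}(i)$ is the height of $X_i$.
By induction on $n<h$, a call with fuel $n$ returns with all stacks unchanged.
Indeed, its inner calls have fuel below $n$, it performs $n$ steps of $\U$, and lines~3 and~4 clear the counters.
A call with fuel at least $h$ makes inner calls with fuel $0,\dots,h-1$ and then performs the last step of $\U$.
This proves the second claim.

Suppose that $\U$ accepts and some run is infinite.
It contains no restart and no call with fuel at least $h$, as both lead to acceptance.
So every call made during the run returns without effect, and we disregard the steps inside these calls.
The remaining steps belong to activations that were pending at the beginning.
Each such activation ends: in line~2 the fuel of its calls grows with every iteration,
and in line~3 it is finite and shrinks.
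Hence there are infinitely many returns.
Let $n_j$ be the height of $X_i$ just before the $j$-th one.
The caller sees this stack as its $X_{1-i}$.
It pushes one more $1$ on a fuel stack, and in line~3 it moves the whole top block of $X_{1-i}$ to $X_i$.
Thus $n_{j+1}\ge n_j+1$, and if $n_j\ge1$ then the caller makes a call with fuel at least $n_j-1$.
This is impossible once $n_j>h$.
\end{proof}

\subsection{The saturated system}

The network will divide all components by a factor that depends on the first one.
We allow for this factor from the outset.

\begin{lemma}\label{l:sat}
There are $d$ and a map $\psi_\iota(x)\in\R^d$, jointly affine in $(x,\iota)\in\R^d\times\R$ with rational
coefficients, with the following property.
Let $0<\delta<\frac12$ and $\iota=4^{-k}$, and define on $[0,1]^d$
\[
\Phi(x)=\sat\Big(\frac{1+\delta}{1-\delta+2\delta x[1]}\,\psi_\iota(x)\Big).
\]
\begin{enumerate}
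\item[(1)] If $\U$ accepts $k$, there is $t_0$ such that $\Phi^t(x)[1]=0$ for all $x$ and all $t\ge t_0$.
\item[(2)] If $\U$ rejects $k$, there are $x^*$ and $m\ge1$ such that $\Phi^t(x^*)[1]=1$ for all $t\ge 0$,
and $\Phi^m$ is constantly $x^*$ on a neighborhood of $x^*$.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{Encoding.}
For an alphabet $\{1,\dots,\nu\}$ let $\chi_a(y)=(y+2a-1)/(2\nu+1)$.
The intervals $\chi_a([0,1])$ are disjoint and lie in $(0,1)$.
Encode a word $a_1a_2\dots$ by $\lim_j\chi_{a_1}\circ\dots\circ\chi_{a_j}(0)$.
Pushing $a$ is the map $\chi_a$, and popping it is $\chi_a^{-1}$.
Encode control states by the midpoints of disjoint closed intervals, and $u$ by itself.

Each rule of $\Mach_k$ is now a map $g_E$ on a closed box $E$ in a fixed cube.
The box is given by the control state, the top letters, and the test on $u$, if any.
The boxes are disjoint; let $\mathcal D$ be their union.
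With $\dist$ the maximum-norm distance and $\Lambda$ a large integer, the continuous map
\[
g(y)=\sat\big(\max_E\,(g_E(y)-\Lambda\dist(y,E))\big)\qquad\text{(componentwise)}
\]
agrees with $g_E$ on each $E$.
Consider the codes of the configurations to which a rule applies and in which $u\in[0,\frac14]\cup\{1\}$.
They form a compact subset of the interior of $\mathcal D$.
Choose a finite union $\mathcal D'$ of closed rational boxes that lies in the interior of $\mathcal D$
and has these codes in its own interior.
For large $\Lambda$, the function $\alarm(y)=\sat(\Lambda\dist(y,\mathcal D'))$
is $0$ near these codes and $1$ outside $\mathcal D$.

Any number in $[0,1]$ can be popped until it leaves the letter intervals.
This gives a finite or infinite word, which we pad arbitrarily if it is finite.
In this way an orbit of $g$ that stays in $\mathcal D$ forever yields an infinite run of $\Mach_k$.
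If $\U$ accepts, there is no such orbit.
Since $\mathcal D$ is compact, all orbits then leave $\mathcal D$ within a bounded number of steps.
If $\U$ rejects, the code $y^*$ of the start configuration has some period $\pi$.
As $g$ is constant near the code at which the restart happens, $g^\pi$ is constant near every point of this orbit.

\emph{Layers.}
The pair $(g,\alarm)$ is built from $y$ and $\iota\in[0,1]$ by affine operations, $\min$ and $\max$,
and hence by affine operations and $v\mapsto v^+$.
A quantity $v$ with $|v|\le C$ can be stored as $\sat(\frac12+\frac v{2C})$, and $v^+=C\,\sat(v/C)$.
So $(g,\alarm)$ is a composition of $\ell$ layers, each an affine map followed by $\sat$.

The vector $x$ has one block for the output of each layer; we write $(y,\alpha)$ for the last block.
It has two more components, $x[1]$ and a flag $s$.
The map $\psi_\iota$ computes each block from the preceding one by the affine map of its layer,
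where the first layer reads $y$.
It assigns $2s$ to $x[1]$, and $4s-2-4\alpha$ to $s$.
The fraction in the definition of $\Phi$ is at least $1$, and it equals $1$ if $x[1]=1$.

\emph{Proof of (1).}
Once $s\le\frac12$, the flag is $0$ from the next step on, and $x[1]=0$ from the step after.
As long as $s>\frac12$, we have $x[1]=1$ after the first step,
so that $\ell$ steps take $y$ to $(g(y),\alarm(y))$.
Within a bounded number of steps this gives $\alpha=1$, and then $s=0$.

\emph{Proof of (2).}
Let $x^*$ have $x[1]=s=1$ and last block $(y^*,0)$, and let its other blocks be the outputs of the layers on $y^*$.
Then $x^*$ has period $\pi\ell$, and $\alpha=0$ and $x[1]=s=1$ along its orbit.
Start close enough to $x^*$.
By continuity, the next $3\pi\ell$ points are close to those of $x^*$, and they have $x[1]=s=1$ exactly.
Since $g^\pi$ is locally constant, $y$ takes the same values as in the orbit of $x^*$ from step $\pi\ell+1$ on.
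The whole vector does so $\ell$ steps later. Thus $m=3\pi\ell$ works.
\end{proof}

\section{Results on FIFO fluid models}

\subsection{The network}

\subparagraph*{Streams and taps.}
A \emph{stream} is an arrival process of rate $1$ whose jobs visit a fixed list of distinct stations,
with a separate class at each.
The \emph{weight} of such a class is its mean service time.
After its last station, a job picks uniformly one of the $N$ \emph{taps} of the stream.
A tap is one more class, after which the job leaves; it has \emph{weight} $\omega$ if its mean service time is $N\omega$.
A \emph{filler} of weight $\omega$ is a class with arrival rate $1$ and mean service time $\omega$,
whose jobs leave after service.
The load of a station $v$ is thus the sum of its weights.
We write it as $1-\sigma_v$ and call $\sigma_v$ the \emph{slack}.
A \emph{valve of rate $\beta$} is a station on a stream that has a single class, of weight $1/(1+\beta)$.

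\subparagraph*{Lags and gains.}
Every station $v$ will lie on exactly one stream.
In a fluid solution, the \emph{lag} $\Delta_v(t)$ is the amount of this stream in $v$ and in its earlier stations.
The stream leaves $v$ at rate $1-\Delta_v'$; in particular $\Delta_v'\le1$.
Let $\Delta_v^-$ be the lag of the preceding station, or $0$ if $v$ is the first.
We use the fluid equations through three rules.
\begin{description}
\item[(L1)] The \emph{gain} of $v$ is $\gain_v=-\sigma_v-\sum\omega\Delta_u'$.
The sum ranges over the classes of $v$ that are fed by another station $u$, and $\omega$ is the weight of the class.
We have $W_v'=\gain_v$ if $W_v>0$, and $W_v'=\gain_v^+$ otherwise.
In particular, $W_v+\sum\omega\Delta_u$ falls at rate $\sigma_v$ while $v$ is nonempty.
\item[(L2)] We have $\Delta_v(t+W_v(t))=\Delta_v^-(t)+W_v(t)$.
\item[(L3)] A valve $v$ of rate $\beta$ has $\Delta_v'\ge-\beta$, with equality while it is nonempty.
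Its \emph{deadline} $e_v(t)=t+\Delta_v(t)/\beta$ satisfies
\[
e_v(t)=\max\Big(e_v(0),\ \max_{s\le t}\big(s+\Delta_v^-(s)/\beta\big)\Big).
\]
\end{description}
Rule (L1) restates~\eqref{e:flow} and~\eqref{e:idle}, and (L2) restates~\eqref{e:fifo}.
For (L3), note that $e_v$ is nondecreasing, is at least $t+\Delta_v^-(t)/\beta$,
and grows only when it equals this value.

\subparagraph*{Parameters.}
Take $d$ and $\psi_\iota$ from Lemma~\ref{l:sat}.
Let $M$ be a large integer.
In this section, $O(\cdot)$ and $o(\cdot)$ refer to $M\to\infty$ and are uniform in $\iota\in[0,1]$.
We fix one $M$ for which all estimates below hold.
Put
\[
n=M^2,\quad \kappa=M^{-4},\quad \mu=M\kappa,\quad r=\frac{800\,\kappa}{M},\quad
\sigma=10\mu-r,\quad f=\frac{\sigma}{1-\sigma}.
\]
The network also depends on affine functions $p_j(x)=p_{j0}+\sum_{i=1}^{2d}p_{ji}\,x[i]$, for $0\le j\le2d$.
We choose them in Section~\ref{s:round}, subject to
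\begin{equation}\label{e:p}
\tfrac12\le p_{j0}\le2,\qquad p_{ji}>0,\qquad \textstyle\sum_{i\ge1}p_{ji}\le 1/M.
\end{equation}

\subparagraph*{Stations.}
The network $\Net_\iota$ has the stream $(\sT)$ and, for each $0\le j\le 2d$,
the streams $(\sG_j,\sV_j)$ and $(\sA_{j,1},\dots,\sA_{j,n},\sS_j)$.
\begin{itemize}
\item The \emph{timer} $\sT$ has a tap of weight $\frac12$ from $\sS_0$.
The weight of its own stream is such that its slack is $\sigma$.
\item The \emph{gate} $\sG_j$ has a tap of weight $(2+p_{j0})\mu/f\le\frac49$ from $\sT$,
and a tap of weight $p_{ji}/20$ from $\sS_i$ for each $i\ge1$.
The weight of its own stream is such that its slack is $2\mu$.
\item The station $\sV_j$ is a valve of rate $4\kappa$.
\item The stations $\sA_{j,1},\dots,\sA_{j,n}$ form the \emph{$j$-th amplifier}.
Each has weight $\kappa^2$ for its own stream, a tap of weight $\frac12$ from $\sV_j$,
and a filler that makes its slack $\kappa$.
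\item The \emph{store} $\sS_j$ is a valve of rate $20\mu$.
\end{itemize}
All loads are below $1$.
We write $\Gamma_j$ for the lag of $\sA_{j,n}$ and $e_j$ for the deadline of $\sS_j$.
The gates, the valves $\sV_j$ and the amplifier stations are the \emph{inner} stations.

Every station other than a valve receives work from outside at rate at least $\frac14$.
Hence its map $t\mapsto t+W_v(t)$ has slope at least $\frac14$, and we may differentiate (L2).
For the timer and the gates this gives
\begin{equation}\label{e:shear}
\Delta_v'(t+W_v(t))=\frac{W_v'(t)}{1+W_v'(t)}.
\end{equation}
By (L3) and~\eqref{e:p}, every fluid solution satisfies:
\begin{description}
\item[(G1)] $\gain_\sT\le r$, with equality while $\sS_0$ is nonempty.
\item[(G2)] $\gain_{\sG_j}\le-\mu-\omega\Delta_\sT'$, where $\omega\le\frac49$ is the weight of the tap from $\sT$.
\end{description}

\subsection{From one recurring configuration to the next}\label{s:round}

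\subparagraph*{Ticks.}
A fluid solution is \emph{quiet} at time $t$ if all inner stations are empty and
$\Delta_\sT$ is nondecreasing on $[t,t+W_\sT(t)]$.
The time $t$ is a \emph{tick} if, in addition, $\sS_0$ is empty and $\sT$ is not.
Ticks are our recurring configurations.
The \emph{size} of a tick is $w=W_\sT(t)/f$, and its \emph{window} is the interval $[t+fw,\,t+fw+w]$.
Its \emph{data} $x\in[0,1]^{2d}$ are the positions of the deadlines in the window:
\[
x[i]=\sat\big((e_i(t)-t-fw)/w\big).
\]

Suppose that a solution is quiet at $t$ and $\sS_0$ is nonempty.
While $\sS_0$ stays nonempty, $W_\sT'=r$, so $\Delta_\sT$ is nondecreasing by~\eqref{e:shear}.
The gates stay empty by (G2), and hence so do all inner stations.
Thus the solution stays quiet until time $e_0(t)$, which is a tick.

\keyIdeas{}
After a tick the timer drains, and its output overloads the gates exactly during the window.
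Each store adds work to the gates until its deadline, so gate $j$ collects a workload proportional to $p_j(x)$.
The valve $\sV_j$ turns this amount into a burst of fixed rate and proportional length.
The burst delays a stream at $n$ stations in a row, and the delayed fluid refills $\sS_j$.
While $\sS_0$ slowly drains, the timer is charged for the next tick.
All weights are positive, but the data are measured from the deadline of $\sS_0$, and this provides subtraction.

We begin with the amplifier.

\begin{lemma}\label{l:amp}
There are rationals $a,b$, depending only on $M$ and both equal to $(1+o(1))M/20$,
such that the following holds whenever the $j$-th amplifier is empty at time $0$.
\begin{enumerate}
\item[(1)] We have $\Delta_{\sS_j}'\le n\kappa$ at all later times.
\item[(2)] Let $\Delta_{\sV_j}(t)=4\kappa(\ell-t)^+$ with $\ell>0$.
Then $\sA_{j,n}$ is nonempty on $(0,\frac32\ell]$, the amplifier is empty from $3\ell$ on, and
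$\max_{t\le3\ell}\,(t+\Gamma_j(t)/(20\mu))=a\ell$.
\item[(3)] In (2), let $j=0$, and let $\sS_0$ and $\sT$ be empty at time $0$.
Then $\sS_0$ is nonempty on $[\frac32\ell,a\ell)$ and empty at $a\ell$.
Moreover, $W_\sT$ is nondecreasing on $[0,a\ell]$ and $W_\sT(a\ell)=rb\ell$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\varphi_0(s)=s$ and $\varphi_l=\varphi_{l-1}+W_{\sA_{j,l}}(\varphi_{l-1})$.
So $\varphi_l(s)$ is the time at which the fluid that entered at time $s$ leaves $\sA_{j,l}$.
By (L2), the lag of that station at that time is $\varphi_l(s)-s$, and the stream leaves it at rate $1/\varphi_l'(s)$.
The tap and the filler bring work to each amplifier station at the rate
\[
u(t)=1-\kappa-\kappa^2-\tfrac12\Delta_{\sV_j}'(t)\ \le\ 1+\kappa-\kappa^2 .
\]
If $\sA_{j,l}$ is nonempty at time $\varphi_{l-1}(s)$, then (L1) gives
\begin{equation}\label{e:phi}
\varphi_l'(s)=u(\varphi_{l-1}(s))\,\varphi_{l-1}'(s)+\kappa^2 .
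\end{equation}
Otherwise $\varphi_l'(s)=\varphi_{l-1}'(s)$.
Hence $\varphi_n'\le(1+\kappa)^n$ and $\Gamma_j'\le1-(1+\kappa)^{-n}\le n\kappa$.
The lag of $\sS_j$ either falls or equals $\Gamma_j$, which proves (1).

For (2) and (3) we scale so that $\ell=1$.
Now $u=1+\kappa-\kappa^2$ before time $1$, and $u=1-\kappa-\kappa^2$ afterwards.
Thus $\varphi_l'\ge(1-2\kappa)^n\ge\frac12$, and the stream reaches each station at rate at most $2$.
So every gain is within $\kappa^2$ of $\kappa$ before time $1$, and within $\kappa^2$ of $-\kappa$ afterwards.
All amplifier stations are therefore nonempty on $(0,\frac32]$ and empty from time $3$ on,
and their workloads are $\kappa(1-|t-1|)^++O(\kappa^2)$.
By (L2), $\Gamma_j(t)$ is a sum of $n$ such workloads, taken at times within $2n\kappa=o(1)$ of $t$.
Hence
\[
\frac{\Gamma_j(t)}{20\mu}=\frac M{20}\Big((1-|t-1|)^++o(1)\Big).
\]
Let $a$ be the maximum of $t+\Gamma_j(t)/(20\mu)$ on $[0,3]$, and let $t_a$ be the last point where it is attained.
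Then $a=(1+o(1))M/20$ and $t_a\le\frac54$.
As long as $\varphi_n(s)\le\frac32$, equation~\eqref{e:phi} holds for all $l$.
Since $u$ is a nonincreasing step function, induction on $l$ shows that $\varphi_l'$ is one too.
So on $[0,\frac32]$ the function $\Gamma_j$ is concave and piecewise linear,
with rational pieces that depend only on $M$.
In particular $a$ is rational. This proves (2).

In (3), rule (L3) gives $\Delta_{\sS_0}=\Gamma_0$ on $[0,t_a]$ and $\Delta_{\sS_0}(t)=20\mu(a-t)$ on $[t_a,a]$,
and the store is nonempty on $(t_a,a)$.
Thus $\Delta_{\sS_0}$ is concave on $[0,a]$.
So the gain of the timer is nondecreasing there, and it equals $r$ after $t_a$.
The timer starts empty, so its workload never falls, and $W_\sT(a)=rb$ for a rational $b\in[a-t_a,a]$.
\end{proof}

We put
\[
K=\mu+\frac{aM}4=(1+o(1))\frac{M^2}{80},\qquad \rho=\frac{rbM}{4f}=1+o(1).
\]

\begin{lemma}\label{l:round}
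Let time $0$ be a tick with size $w$ and data $x$.
Let $\theta=(1+f)w$ be the end of its window, and put $\hat e_j=\theta+Kw\,p_j(x)$.
Then $\hat e_0$ is a tick of size $\rho\,p_0(x)\,w$, and
$e_j(\hat e_0)=\max(e_j(0),\hat e_j,\hat e_0)$ for all $j$.
At each time in $[0,\hat e_0]$, one of $\sT,\sG_0,\sA_{0,n},\sS_0$ is nonempty.
\end{lemma}
\begin{proof}
We first assume the following on $[0,\hat e_0]$, and we justify it at the end:
\begin{equation}\tag{$*$}
\Delta_\sT'=-f\ \text{ in the window},\qquad \Delta_\sT'\ge0\ \text{ outside it}.
\end{equation}

\emph{The gates.}
Outside the window, each gate has gain at most $-\mu$, by (G2).
In the window its gain is
\[
\mu p_{j0}-\sum_{i\ge1}\frac{p_{ji}}{20}\,\Delta_{\sS_i}'\ \ge\ \frac\mu2-\frac{n\kappa}{20M}
\ =\ \frac\mu2-\frac\mu{20}\ >\ 0,
\]
by Lemma~\ref{l:amp}(1).
So $W_{\sG_j}$ is $0$ before the window, rises to some value $h_j$ at time $\theta$,
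then falls at rate at least $\mu$ to $0$, and stays there.
By (L2) and~\eqref{e:shear}, $\Delta_{\sG_j}$ is nondecreasing until time $o_j=\theta+h_j$, where it equals $h_j$.
Then it falls to $0$ at rate at least $\mu>4\kappa$.

\emph{The valves.}
By (L3), $\Delta_{\sV_j}$ is nondecreasing until $o_j$, and
$\Delta_{\sV_j}(o_j+t)=4\kappa(\ell_j-t)^+$ with $\ell_j=h_j/(4\kappa)$.
Hence the $j$-th amplifier stays empty until $o_j>\theta$.
So in the window $\Delta_{\sS_i}(t)=20\mu\,(e_i(0)-t)^+$.
Integrating the gain of the gate gives
\[
h_j=\mu w\,p_j(x),\qquad \ell_j=Mw\,p_j(x)/4,\qquad o_j+a\ell_j=\hat e_j .
\]

\emph{The stores.}
Lemma~\ref{l:amp}(2) applies from time $o_j$.
The stations $\sG_j$ and $\sV_j$ and the $j$-th amplifier are empty from $o_j+3\ell_j=O(M)w$ on,
which is before $\hat e_0\ge Kw/2$.
The formula for $e_j(\hat e_0)$ follows from (L3).

\emph{The timer.}
Until $o_0$ we have $\Delta_{\sS_0}=0$.
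So $W_\sT$ falls at rate $\sigma$, reaches $0$ at time $fw/\sigma=\theta$, and is $0$ on $[\theta,o_0]$.
By Lemma~\ref{l:amp}(3), it is nondecreasing on $[o_0,\hat e_0]$ and ends at $rb\ell_0=f\rho\,p_0(x)\,w$,
and $\sS_0$ is empty at $\hat e_0$.
By~\eqref{e:shear}, $\hat e_0$ is a tick of the stated size.

The timer is nonempty on $[0,\theta)$.
The gate $\sG_0$ is nonempty on $[\theta,o_0]$, since its workload falls at rate at most $\frac34$.
The station $\sA_{0,n}$ is nonempty on $(o_0,o_0+\frac32\ell_0]$,
and $\sS_0$ is nonempty on $[o_0+\frac32\ell_0,\hat e_0)$.

\emph{Closing the loop.}
On $[0,fw]$, assumption $(*)$ holds because the solution is quiet at time $0$.
After $fw$, it follows by~\eqref{e:shear} from the behavior of $W_\sT$ described above.
Let $t^*$ be the largest time up to which $(*)$ holds, and suppose that $t^*<\hat e_0$.
Each conclusion above about a time $t$ uses $(*)$ only up to $t$, so the description is valid up to $t^*$.
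Hence one of $\sT,\sG_0,\sA_{0,n},\sS_0$ is nonempty at $t^*$.
By (L2), its lag on some interval after $t^*$ is fixed by what happened up to $t^*$, so it continues as described.
In the list $\sG_0,\sV_0,\text{the $0$-th amplifier},\sS_0,\sT$,
the only varying input of each item after the first is the lag of the preceding item.
So all items after the nonempty station continue as described for some time too.
In particular $\Delta_\sT$ does, which contradicts the choice of $t^*$.
\end{proof}

We call the interval $[0,\hat e_0]$ a \emph{round}, and we say that it \emph{sets} the deadlines $\hat e_j$.
Every round is followed by another one.
A round is \emph{exact} if $e_j(0)\le\hat e_0$ for all $j$.

\subparagraph*{The choice of weights.}
Let $\delta=1/(10dM)$. For $x\in[0,1]^{2d}$ and $1\le i\le d$ define
\begin{gather*}
\gamma(x)=1-\delta+2\delta\,x[1]+\delta\sum_{l=1}^d\big(x[l]+x[d+l]-1\big),\\
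\tau_i(x)=(1+\delta)\,\psi_\iota(x[1],\dots,x[d])[i],\qquad \tau_{d+i}(x)=\gamma(x)-\tau_i(x).
\end{gather*}
We choose
\[
p_0=\gamma/\rho,\qquad p_j=p_0+(\tau_j+f\gamma)/K\quad(1\le j\le 2d).
\]
The linear coefficients of $\gamma$ are at least $\delta$ and sum to at most $0.4/M$,
and its constant term is $1+o(1)$.
All coefficients of $p_j-p_0$ are $O(M^{-2})$.
Hence~\eqref{e:p} holds.
This completes the definition of $\Net_\iota$.
Only mean service times at the gates depend on $\iota$, and they are affine in $\iota$ with rational coefficients.

By Lemma~\ref{l:round}, the next tick has size $w'=\gamma(x)w$, and
\begin{equation}\label{e:next}
\hat e_j=\hat e_0+fw'+\frac{\tau_j(x)}{\gamma(x)}\,w'\qquad(j\ge1).
\end{equation}
Let $\Psi(x)=\sat(\tau(x)/\gamma(x))$. We obtain:
\begin{description}
\item[(R1)] A round multiplies the size by $\gamma(x)$. An exact round replaces the data $x$ by $\Psi(x)$.
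\item[(R2)] A deadline set by a round is earlier than the end of the next round.
\end{description}
For (R2), note that $\hat e_j-\hat e_0=O(1)w'$, whereas the next round lasts at least $Kw'/2$.

Since $\sat(1-y)=1-\sat(y)$, every vector in the image of $\Psi$ satisfies $x[d+i]=1-x[i]$ for all $i$.
On such vectors $\gamma(x)=1-\delta+2\delta x[1]$, and $\Psi$ acts on the first $d$ components as $\Phi$.
For $\iota=4^{-k}$, Lemma~\ref{l:sat} and the continuity of $\Psi$ therefore give:
\begin{description}
\item[(R3)] If $\U$ accepts $k$, then $\gamma(\Psi^t(x))=1-\delta$ for all $x$ and all $t>t_0$.
\item[(R4)] If $\U$ rejects $k$, there is $x^*\in[0,1]^{2d}$ such that $\gamma(\Psi^t(x^*))=1+\delta$ for all $t$,
and $\Psi^{2m}$ is constantly $x^*$ near $x^*$.
\end{description}

\subsection{Reaching a recurring configuration}

We now consider a solution that starts with arbitrary amounts of fluid, in an arbitrary order.
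We measure the inner stations, and then all stations except $\sS_1,\dots,\sS_{2d}$, by
\[
F=\max_{j,l}\{W_{\sG_j},\ \Delta_{\sV_j},\ W_{\sA_{j,l}},\ \Gamma_j/n\},\qquad
Z=\max\{F,\ W_\sT,\ \Delta_\sT,\ \Delta_{\sS_0}/n\}.
\]

\keyIdeas{}
The inner stations are fed only by drops of $\Delta_\sT$.
The timer charges much more slowly than they drain.
Hence, once the timer has been empty, whatever was in the inner stations dies out before it can come back to them.

\begin{lemma}\label{l:flush}
Let $0\le\eta\le z$. Suppose that $F(0)\le z$, and that $\Delta_\sT(s)-\Delta_\sT(t)\le\eta$
whenever $0\le s\le t\le t_1$.
Then for $t\le t_1$:
(1)~$F(t)\le3z$;
(2)~$F(t)\le\eta+\kappa z$ if $t\ge4z/\kappa$; and
(3)~$F(t)=0$ if $\eta=0$ and $t\ge5z/\kappa$.
\end{lemma}
\begin{proof}
We scale so that $z=1$.
By (G2), $W_{\sG_j}(t)\le(1-\mu t)^++\eta\le2$.
Until time $W_{\sG_j}(0)\le1$ we have $\Delta_{\sG_j}\le2$, and afterwards (L2) applies.
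So $\Delta_{\sG_j}\le2$ always, and $\Delta_{\sG_j}\le\eta$ from time $1/\mu+2\le1/(2\kappa)$ on.
By (L3), $\Delta_{\sV_j}\le2$ always, and $\Delta_{\sV_j}\le\eta$ from time $1/\kappa$ on.

For $v=\sA_{j,l}$ let $\hat W_v=W_v+\frac12\Delta_{\sV_j}+\kappa^2\Delta_v^-$.
By (L1), it falls at rate $\kappa$ while $v$ is nonempty.
We show by induction on $l$ that $\hat W_v\le2$ and $\Delta_v\le n+2l$.
By hypothesis, $\kappa^2\Delta_v^-\le3n\kappa^2\le\kappa$.
So $\hat W_v\le2$ at time $0$ and whenever $v$ is empty, and hence always.
The bound on $\Delta_v$ follows from (L2), since $\Delta_v\le n+1$ until time $W_v(0)$.
This proves (1).

After time $1/\kappa$, we have $\hat W_v\le\eta+\kappa$ whenever $v$ is empty.
Hence $\hat W_v\le\eta+\kappa$ from time $3/\kappa$ on.
For $t\ge4/\kappa$, the lag $\Gamma_j(t)$ is a sum of $n$ workloads taken at times at least $t-2n\ge3/\kappa$.
This proves (2).
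For (3) we apply (2) repeatedly. The total time is at most $\frac4\kappa(1+\kappa+\kappa^2+\cdots)\le\frac5\kappa$.
\end{proof}

\begin{lemma}\label{l:entry}
There is $H_1$ such that every fluid solution has a time $t\le H_1Z(0)$ that is a tick or satisfies $Z(t)=0$.
\end{lemma}
\begin{proof}
Let $Z(0)=1$. It suffices to find, within a bounded time, a tick or a time with $Z\le\frac12$.
Indeed, we can then scale and repeat, and if no tick is ever found, the times converge to a zero of $Z$.

While the timer is nonempty, $W_\sT+\frac12\Delta_{\sS_0}$ falls at rate $\sigma\ge9\mu$,
and it starts at a value of at most $1+n/2$.
So the timer is empty at some time $s\le M/(10\kappa)$.
Until then $W_\sT\le1+rs\le81$ by (G1), and $\Delta_\sT\le81$ by (L2).
Lemma~\ref{l:flush}(1) gives $F(s)\le z$, where $z=243$.

On $[s,s+5z/\kappa]$, both $W_\sT$ and $\Delta_\sT$ are at most $\eta=5zr/\kappa=O(1/M)$.
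By Lemma~\ref{l:flush}(2), we have $F\le\eta+\kappa z\le\frac12$ on $J=[s+4z/\kappa,\,s+5z/\kappa]$.
If $\sS_0$ is empty at some time in $J$, then $\Delta_{\sS_0}=\Gamma_0$ and $Z\le\frac12$ at that time.
Otherwise $W_\sT$ increases throughout $J$.
Then $\Delta_\sT$ is nondecreasing from one time unit after the start of $J$,
until the fluid that is in $\sT$ at the end of $J$ has left.
By Lemma~\ref{l:flush}(3), the solution is quiet at the end of $J$.
A tick follows at the deadline of $\sS_0$, which is bounded because $\Delta_{\sS_0}'\le1$.
\end{proof}

\subsection{The fluid stability problem}

From now on $\iota=4^{-k}$, and constants may depend on $k$.

\subparagraph*{The accepting case.}
The initial contents of the stores may corrupt the data, but only until their deadlines.
After that the rounds are exact, and they eventually shrink geometrically.

\begin{lemma}\label{l:accept}
If $\U$ accepts $k$, then the fluid model of $\Net_\iota$ is stable.
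\end{lemma}
\begin{proof}
Let $|Q(0)|\le1$, and let $t_1$ be the time given by Lemma~\ref{l:entry}.
We have $Z>0$ throughout every round.
Consecutive ticks either tend to infinity or converge.
In the latter case their sizes tend to $0$, so $Z=0$ at the limit.

We claim that every $t\ge t_1$ with $Z(t)>0$ lies in a round that starts at or after $t_1$.
If $Z$ has no zero in $[t_1,t]$, then $t_1$ is a tick, and the rounds that follow it reach $t$.
Otherwise, let $t'$ be the last zero of $Z$ before $t$.
Lemma~\ref{l:entry}, applied just after $t'$, gives a tick in $(t',t)$, and the rounds that follow it reach $t$.

So after $t_1$ the amplifiers are nonempty only in rounds.
Let $t_2=\max_je_j(t_1)$; this time is bounded by a constant.
By (L3), for $t\ge t_1$ the deadline $e_j(t)$ is at most the maximum of $t$, $t_2$,
and the deadlines set by the rounds that started in $[t_1,t)$.
Together with (R2), this has two consequences.
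First, every round that starts after $t_2$ is exact.
Second, the network is empty at each time $t\ge t_2$ with $Z(t)=0$.

If $Z(t_2)>0$, then $t_2$ lies in a round, whose size is bounded because solutions are Lipschitz.
By (R1) and (R3), after a bounded number of further rounds each round multiplies the size by $1-\delta$.
The length of a round is at most a constant times its size.
So the ticks converge within a bounded time, and $Z=0$ at the limit.

By scaling, there is $H$ such that every solution is empty at some time $t\le H|Q(0)|$.
It then stays empty.
Otherwise, take a later time at which it is nonempty, and the last time before it at which it is empty.
The same bound, applied just after this last time, gives a contradiction.
\end{proof}

\subparagraph*{The rejecting case.}
Here we need a witness of growth that survives small errors, and that does not mention the order of the fluid.
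We use a short stretch of workloads before a tick.
Take $x^*$ from (R4) and put $y_j=\tau_j(x^*)/\gamma(x^*)$.
For $s\in[0,1]$, let $W^*(s)$ be the following vector of workloads.
The inner stations are empty, and $W^*_\sT(s)=f-r(2-s)$.
The store $\sS_j$ holds the amount $20\mu\,(e_j^*-s)^+$, where $e_0^*=2$ and $e_j^*=2+f+y_j$ for $j\ge1$.
A fluid solution, or a path, \emph{matches at $(t,z)$ with error $\zeta$} if
\[
|W(t+zs)-zW^*(s)|\le\zeta z\qquad\text{for all }s\in[0,1].
\]

\begin{lemma}\label{l:reject}
If $\U$ rejects $k$, there are $\zeta>0$ and $H$ with the following property.
Every fluid solution that matches at $(0,1)$ with error $\zeta$
matches at some $(t,z)$ with error $0$, where $1\le t\le H$ and $z\ge2$, and it is nonempty throughout $[0,t]$.
\end{lemma}
\begin{proof}
For small $\zeta$, the store $\sS_0$ is nonempty on $[0,1]$, and $W_\sT\le\frac12$ there.
So $W_\sT$ increases on $[0,1]$, and $\Delta_\sT$ is nondecreasing on $[\frac12,1+W_\sT(1)]$.
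Moreover, $F(\frac12)$ tends to $0$ with $\zeta$.
By Lemma~\ref{l:flush}(3), the solution is quiet at time $1$, and so it reaches a tick.
As $\zeta\to0$, the time of this tick tends to $2$, its size to $1$, its data to $\Psi(x^*)$,
and its deadlines to $\max(2,e_j^*)$.
Hence the first round is exact, and by (R2) so are all later ones.

By (R4) and continuity, for small $\zeta$ the data equal $x^*$ after $4m-1$ rounds.
From then on the data are periodic, and every round multiplies the size by $1+\delta$.
So after a bounded number of rounds, some round starts with data $x^*$
and ends in a tick $\hat e_0$ of size $z\ge2$.
This round lasts at least $Kz/4$, and its inner stations are empty after its first $O(M)z$ time units.
By (G1) and~\eqref{e:next}, the solution matches at $(\hat e_0-2z,\,z)$ with error $0$.
It is nonempty until then by Lemma~\ref{l:round}.
\end{proof}

A matching solution exists.
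Let $t^\circ=f/r-2=(1+o(1))M^2/80$.
Let $Q^\circ$ be the vector in which $\sS_j$ holds the amount $20\mu\,(t^\circ+e_j^*)>0$, and all other stations are empty.
Every solution that starts in $Q^\circ$ is quiet until time $t^\circ+2$, with $W_\sT(t)=rt$.
So it is nonempty on $[0,t^\circ]$ and matches at $(t^\circ,1)$ with error $0$.
Such solutions exist by Lemma~\ref{l:limit}, and by Lemma~\ref{l:reject} they are unbounded.
Together with Lemma~\ref{l:accept} and the choice of $\U$, this gives:

\begin{theorem}\label{th:fluid}
The fluid stability problem for FIFO networks is undecidable, already for the networks $\Net_\iota$.
\end{theorem}

\section{Results on probabilistic FIFO networks}

An unbounded fluid solution does not by itself make the Markov chain unstable,
since random fluctuations may lead away from it.

\keyIdeas{}
By Lemma~\ref{l:reject}, the fluid dynamics remove a small error completely while the scale doubles.
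The elapsed time stays proportional to the scale.
So on a regular path the fluctuations are small at every scale, and errors never accumulate.

\begin{lemma}\label{l:transient}
If $\U$ rejects $k$, then $\Net_\iota$ is transient.
\end{lemma}
\begin{proof}
Take $\zeta$ and $H$ from Lemma~\ref{l:reject}, with $H\ge t^\circ$.
We claim that there is $\eta>0$ with the following property.
Let $z\ge1/\eta$ and $t\le Hz$, and let an $(\eta,z)$-regular path match at $(t,z)$ with error $\zeta$.
Then it matches with error $\zeta$ at some $(t',z')$, where $z'\ge2z$ and $t+z\le t'\le t+Hz$,
and it is nonempty on $[t,t']$.

If not, take counterexamples with $\eta\to0$, shift them by $t$ and scale them by $z$.
By Lemma~\ref{l:limit}, a subsequence converges to a fluid solution that matches at $(0,1)$ with error $\zeta$.
Lemma~\ref{l:reject} gives this solution a match with error $0$, before which it is bounded away from $0$.
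By uniform convergence, all but finitely many paths of the subsequence have the claimed property,
a contradiction.

Note that $t'\le2Hz\le Hz'$, and that an $(\eta,z)$-regular path is $(\eta,z')$-regular.
So the claim can be applied again and again, and the path is never empty after time $t$.

Now start the network with the queue lengths $\lfloor zQ^\circ\rfloor$.
This defines a configuration, because only stations with a single class are nonempty.
By Lemma~\ref{l:limit} again, after decreasing $\eta$, every $(\eta,z)$-regular path from it with $z\ge1/\eta$
is nonempty on $[0,t^\circ z]$ and matches at $(t^\circ z,z)$ with error $\zeta$.
For large $z$ such paths have positive probability, and they never visit the empty configuration.
Finally, the starting configuration is reachable from the empty one:
let jobs arrive and cross the amplifiers one at a time, while no other event occurs.
Hence the empty configuration is transient.
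\end{proof}

We combine Lemma~\ref{l:accept}, Theorem~\ref{th:dai} and Lemma~\ref{l:transient}.
The network $\Net_{4^{-k}}$ is computable from $k$, so the choice of $\U$ yields:

\begin{theorem}\label{th:main}
If $\U$ accepts $k$, then $\Net_{4^{-k}}$ is stable and its long-run average number of jobs is almost surely finite.
If $\U$ rejects $k$, then $\Net_{4^{-k}}$ is transient and its number of jobs almost surely tends to infinity.
Hence the stability problem and the long-run average problem for FIFO networks are undecidable.
This holds even if the stations, classes, arrival rates and routing are fixed, and all loads are below $1$.
\end{theorem}

The machine $\U$ accepts infinitely many inputs and rejects infinitely many,
as otherwise a finite or cofinite set would separate them.
So stability and transience alternate infinitely often along the sequence $4^{-k}$.
A semialgebraic set meets a segment in finitely many intervals. Thus:

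\begin{corollary}\label{cor:region}
The set of $\iota\in[0,1]$ for which $\Net_\iota$ is stable has infinitely many connected components.
In particular, there is a FIFO network whose set of stable vectors of mean service times is not semialgebraic.
\end{corollary}

\subparagraph*{Remark.}
The network $\Net_\iota$ is very large, its loads are close to $1$, and the last step of a route is random.
Our proof does not cover networks with few stations, with small loads, or with deterministic routes.

\end{document}
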